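\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\He}{d_{\mathrm{H}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

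\title{Asymptotic equivalence of a random dot product graph\\ and its latent positions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare a $d$-dimensional random dot product graph, with $n$ vertices and degrees of order $n\rho\ge\log n$, to Euclidean data. We construct a randomized spectral embedding whose $n$ rows are jointly close in total variation to independent normal vectors centered at the latent positions, up to a rotation, for any variance $\sigma^2\gg1/(n\rho)$. Conversely, when inner products are bounded away from $0$ and $1$, such normal vectors with $\sigma^2\le c/(n\rho)$ suffice to simulate the graph. We then determine when the graph is asymptotically equivalent, in Le Cam's sense, to observing the i.i.d.\ latent positions themselves, up to a rotation. If the square root of the latent density has smoothness $\beta>1$, the Le Cam distance tends to zero when $n\rho\gg n^\gamma$ and to one when $n\rho\ll n^\gamma$, where $\gamma=\max\{1/\beta,\,(d+4)/(4\beta+2d)\}$.
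\end{abstract}

\section{Introduction}

A common way to analyze a network is to embed its vertices in Euclidean space and treat the embedded points as an ordinary sample. For random dot product graphs, the central limit theorem of \citet{athreya} justifies this for any fixed number of vertices. Most procedures, however, use all $n$ points. \citet{athreya} therefore proposed extending their theorem to all $n$ rows, with the aim of carrying Euclidean estimation, testing and clustering over to graphs. They also asked for the Fisher information of the model. Behind both problems lies one question: which Euclidean data set carries the same information as the graph?

We answer this question using Le Cam's comparison of experiments. Let the edge probabilities be $\rho X_i\cdot X_j$. For fixed latent positions, we show that the graph can be converted into independent observations $N(X_i,\sigma^2I)$, $i\le n$, with total variation error $C/(\sigma\sqrt{n\rho})$. Observations of this form with $\sigma^2\le c/(n\rho)$ can be converted back into the graph (Theorem~\ref{thm:gauss}). Both conversions are up to the unidentifiable rotation. Randomization is unavoidable in the first one, since any function of a finite graph has a discrete law.

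When the $X_i$ are drawn from an unknown density $f$, even the Gaussian noise can be removed. If $\sqrt f$ has smoothness $\beta>1$, the graph is asymptotically equivalent to the latent sample as soon as
\begin{equation}\label{eq:gamma}
n\rho\gg n^{\gamma},\qquad \gamma=\max\Bigl\{\frac1\beta,\ \frac{d+4}{4\beta+2d}\Bigr\},
\end{equation}
and the Le Cam distance tends to its maximal value when $n\rho\ll n^\gamma$ (Theorem~\ref{thm:equiv}). Above the threshold, every rotation-invariant estimator, test or confidence set based on the unobserved positions has a counterpart based on the graph with asymptotically the same law. For dense graphs this holds for every $\beta>1$. For smooth enough densities it holds with degrees as small as any power of $n$.

Section~\ref{sec:background} reviews earlier work. Section~\ref{sec:gauss} proves the Gaussian comparison, Section~\ref{sec:equiv} proves the equivalence theorem, and Section~\ref{sec:disc} lists what remains open.

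\section{Background and Related Work}\label{sec:background}

The limit theorem of \citet{athreya} has been extended to sparse graphs and Laplacians \citep{tangpriebe}, to indefinite models \citep{rubin}, and to degrees of order $\log n$ \citep{xie}. \citet{xiexu} compute the Fisher information for one latent position and attain it with a one-step estimator. These distributional results concern a bounded number of rows.

For inference on the latent distribution, it is known for particular procedures that estimated positions can replace true ones. Examples are a kernel two-sample test \citep{tang17}, $U$-statistics \citep{levin}, and parametric estimation in latent structure graphs \citep{lsm}. For stochastic blockmodels, \citet{bickel} show that the likelihood behaves as if the labels were observed. There the positions take finitely many values and can be recovered exactly, which is impossible when they have a density. Theorem~\ref{thm:equiv} covers all invariant procedures simultaneously, over a nonparametric class, and locates the sparsity at which this stops being possible.

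Nonparametric asymptotic equivalence goes back to \citet{brownlow} and \citet{nussbaum}; see \citet{lecam} for the general theory. The closest latent variable result we know is that of \citet{rasch}, who give a Gaussian approximation of the mixture Rasch model. In that model the rows of the data are independent, whereas every edge of a graph involves two unknown positions. We know of no earlier nonparametric equivalence theorem between a latent position graph and its latent sample.

Several of our tools are borrowed. As in \citet{athreya}, the embedding rests on one step of the power method. Reductions from Bernoulli to Gaussian data with two-point parameter sets are used in average-case complexity \citep{bbh}. The idea of building a reduction from a signed kernel with small negative part is developed by \citet{lou} for several location models. We prove positivity of our kernels by the induction used for monomer--dimer and polymer systems \citep{hl,dobrushin}. To remove noise we use the probability flow equation of diffusion models \citep{song}, together with the two-stage sample splitting of \citet{nussbaum}. Our smoothness classes are the flat H\"older classes of \citet{ray}. The lower bound uses a truncated version of the integration by parts behind the van Trees inequality \citep{gill}.

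\section{Gaussian comparison for all rows of a random dot product graph}\label{sec:gauss}

Throughout, $d$ is fixed, $n\ge3$, and $\rho\in(0,1]$ is known and may depend on $n$. We put $D=n\rho$.

\begin{definition}[Random dot product graph]
Let $X\in\R^{n\times d}$ have rows $X_i$ with $X_i\cdot X_j\in[0,1]$ for all $i,j$, and let $P=\rho XX^\top$. The adjacency matrix $A$ is symmetric with zero diagonal, and the entries $A_{ij}\sim\mathrm{Bern}(P_{ij})$, $i<j$, are independent. The experiment of observing $A$ is denoted by $\cG_n(\rho)$.
\end{definition}

The law of $A$ is unchanged when $X$ is multiplied on the right by an orthogonal matrix. We therefore hide the coordinate frame in the Euclidean experiments as well.

\begin{definition}[Gaussian experiment and deficiency]
Let $\Xi\in\R^{n\times d}$ have independent standard normal entries, and let $U$ be an independent Haar orthogonal $d\times d$ matrix. The experiment of observing $(X+\sigma\Xi)U$ is denoted by $\cN_n(\sigma)$. For experiments $\mathcal E=(P_\theta)$ and $\mathcal E'=(P'_\theta)$ with a common parameter set, the deficiency is
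\[
\delta(\mathcal E,\mathcal E')=\inf_K\sup_\theta\TV(KP_\theta,P'_\theta)\in[0,1],
\]
where $K$ ranges over Markov kernels. The Le Cam distance is the larger of $\delta(\mathcal E,\mathcal E')$ and $\delta(\mathcal E',\mathcal E)$.
\end{definition}

Deficiency obeys the triangle inequality. For a loss with values in $[0,1]$, any risk attainable in $\mathcal E'$ is attainable in $\mathcal E$ up to $\delta(\mathcal E,\mathcal E')$.

\begin{theorem}\label{thm:gauss}
Let $0<\kappa<1$ and $D\ge\log n$. There are constants $c,C>0$, depending only on $d$ and $\kappa$, with the following properties.

\textup{(a)} For $0<\sigma\le1$ there is a randomized embedding $\tilde X=\tilde X(A)\in\R^{n\times d}$ such that, for every $X$ with $X^\top X\succeq\kappa nI$,
\[
\TV\bigl(\tilde X,\ XQ+\sigma\Xi\bigr)\le\frac{C}{\sigma\sqrt D}
\]
for some random orthogonal matrix $Q$ independent of $\Xi$. Hence $\delta(\cG_n(\rho),\cN_n(\sigma))\le C/(\sigma\sqrt D)$ on this parameter set.

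\textup{(b)} If $\sigma^2D\le c$, then $\delta(\cN_n(\sigma),\cG_n(\rho))\le C/n$ on the set of $X$ with $\kappa\le X_i\cdot X_j\le1-\kappa$ for all $i\ne j$.
\end{theorem}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and $\varphi_t$ for the density of $N(0,tI_d)$. The letters $\xi,\xi',\zeta$ denote independent standard normal vectors in $\R^d$. For complex vectors, $z\cdot w$ is bilinear. The Hellinger distance is $\He(p,q)=\|\sqrt p-\sqrt q\|_{L^2}$. It dominates $\TV$, and its square is subadditive over products. The constants $c,C$ may change at each occurrence. In this section $L=\sigma^2D$.

In each direction we write down a signed kernel whose expectation is known exactly, and show that it is nonnegative outside a rare event. Positivity comes from the following standard lemma.

\begin{lemma}\label{lem:polymer}
Assign a real weight $w(J)$ to each nonempty subset $J$ of a finite set $E$. For $S\subseteq E$ let $\cZ(S)$ be the sum of $\prod_rw(J_r)$ over all families $\{J_r\}$ of disjoint nonempty subsets of $S$, the empty family contributing $1$. If $\sum_{J\ni e}2^{|J|}|w(J)|\le1$ for all $e\in E$, then $\cZ(E)>0$.
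\end{lemma}

\begin{proof}
We show by induction on $|S|$ that $\cZ(S)\ge\frac12\cZ(S\setminus e)>0$ for $e\in S$. We have
\[
\cZ(S)=\cZ(S\setminus e)+\sum_{e\in J\subseteq S}w(J)\cZ(S\setminus J).
\]
The induction hypothesis gives $0<\cZ(S\setminus J)\le2^{|J|-1}\cZ(S\setminus e)$, and the claim follows.
\end{proof}

The next proposition turns part of one row of $A$ into a normal vector. Its error is small enough to be summed over $n$ rows.

\begin{proposition}\label{prop:row}
Let $B_j\sim\mathrm{Bern}(p_j)$ be at most $n$ independent variables with $p_j\le\rho$. Let $u_j\in\R^d$ be known vectors with $|u_j|\le b/D$, and put
\[
\mu=\sum_jp_ju_j,\qquad\Gamma=\sum_jp_j^2u_ju_j^\top .
\]
If $D\ge\log n$ and $L\ge C(b,d)$, there is a Markov kernel, not depending on the $p_j$, which maps $(B_j)$ to a vector whose law $\nu$ satisfies
\[
\He^2\bigl(\nu,N(\mu,\sigma^2I-\Gamma)\bigr)\le\frac{C(b,d)}{nL^2}.
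\]
\end{proposition}

\begin{proof}
Let $S=\{j:B_j=1\}$ and define
\begin{equation}\label{eq:kS}
k_S(y)=\prod_{j\in S}(1-u_j\cdot\nabla)\,\varphi_{\sigma^2}(y)
=\varphi_{\sigma^2}(y)\,\Ex_\xi\prod_{j\in S}\Bigl(1+\frac{u_j\cdot(y+\ii\sigma\xi)}{\sigma^2}\Bigr).
\end{equation}
The second expression follows by differentiating the identity $\varphi_{\sigma^2}(y-v)=\varphi_{\sigma^2}(y)\Ex e^{v\cdot(y+\ii\sigma\xi)/\sigma^2}$ at $v=0$. Note that $\int k_S=1$. Our kernel draws from the density proportional to the positive part of $k_S$. With $\bar k=\Ex k_S$ we have $\|\nu-\bar k\|_{L^1}\le2\Ex\int(k_S)_-$.

We first bound the negative part. Suppose that $|S|\le LD/(16b^2)$ and $|y|\le L/(2b)$. Then $a_j=1+u_j\cdot y/\sigma^2\ge1/2$. By Wick's formula, the expectation in \eqref{eq:kS} is $\cZ(S)\prod_{j\in S}a_j$, where only pairs have nonzero weight and
\[
w(\{j,l\})=-\frac{u_j\cdot u_l}{\sigma^2a_ja_l},\qquad|w(\{j,l\})|\le\frac{4b^2}{LD}.
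\]
Lemma~\ref{lem:polymer} gives $k_S(y)>0$. Now take $y=\sigma\zeta$. Since $\Ex e^{|S|}\le e^{2D}$ and $\Ex e^{|\zeta|^2/4}=2^{d/2}$, the two conditions fail with probability at most $C\exp(2D-LD/(16b^2))$. In all cases
\[
|k_S(y)|\le\varphi_{\sigma^2}(y)\,\Ex_\xi(1+at)^{|S|},\qquad a=\frac{b}{\sqrt{LD}},\quad t=|\zeta|+|\xi|.
\]
For $L\ge16b^2$, averaging over $S$ gives
\[
\Ex_S(1+at)^{2|S|}\le\exp(2Dat+Da^2t^2)\le\exp(D+t^2/8),
\]
and $\Ex e^{t^2/8}\le2^d$. By Cauchy--Schwarz, for $L$ large,
\begin{equation}\label{eq:neg}
\|\nu-\bar k\|_{L^1}\le Ce^{-cLD}\le C/(nL^2).
\end{equation}

Next we identify $\bar k=\prod_j(1-p_ju_j\cdot\nabla)\varphi_{\sigma^2}$. Since $\|\Gamma\|\le b^2/n\le b^2\sigma^2/L$, the matrix $\Sigma=\sigma^2I-\Gamma$ satisfies $\Sigma\succeq3\sigma^2I/4$ for $L$ large. Put $c_j=p_j\Sigma^{-1/2}u_j$. Then $|c_j|^2\le C/(nL)$ and $\sigma^2\Sigma^{-1}=I+\sum_jc_jc_j^\top$. After the change of variables $y=\mu+\Sigma^{1/2}v$, the signed density $\bar k$ has Laplace transform $e^{z\cdot z/2}F(z)$, where
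\[
F(z)=\prod_j(1+c_j\cdot z)\exp\bigl(-c_j\cdot z+\tfrac12(c_j\cdot z)^2\bigr).
\]
For complex $w$, the number $(1+w)e^{-w+w^2/2}$ has modulus at most $e^{|w|^2}$ and differs from $1$ by at most $C|w|^3e^{C|w|^2}$. Hence
\[
|F(z)-1|\le Cn^{-1/2}L^{-3/2}|z|^3e^{C|z|^2/L}.
\]
Let $q$ be the density of $N(\mu,\Sigma)$; then $\bar k/q\in L^2(q)$. If $\bar k/q=\sum_\alpha f_\alpha\mathrm{He}_\alpha(v)$ is its Hermite expansion, then $F(z)=\sum_\alpha f_\alpha z^\alpha$. Therefore
\[
\int\frac{(\bar k-q)^2}{q}=\sum_{\alpha\ne0}\alpha!f_\alpha^2=\pi^{-d}\int_{\mathbb C^d}|F(z)-1|^2e^{-|z|^2}dz\le\frac{C}{nL^3}.
\]
Finally, $\He^2(\nu,\bar k_+)\le\|\nu-\bar k\|_{L^1}$ and $\He^2(\bar k_+,q)\le\int(\bar k-q)^2/q$. Together with \eqref{eq:neg}, these prove the proposition.
\end{proof}

We shall take the $u_j$ from a pilot spectral embedding. We use Theorem~5.2 of \citet{leirinaldo}: if the edges of a graph are independent with probabilities at most $D/n$, and $D\ge\log n$, then $\|A-\Ex A\|\le C\sqrt D$ with probability at least $1-1/n$. The matrices $\Ex A$ and $P$ differ only on the diagonal, so with the same probability
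\begin{equation}\label{eq:LR}
\|A-P\|\le C\sqrt D .
\end{equation}

Split the vertices uniformly at random into groups $I_1,I_2,I_3$ whose sizes differ by at most one. Let $\cS$ be the $\sigma$-field generated by this partition and the edges within groups. Let $\hat V_a$ be the matrix of orthonormal eigenvectors for the $d$ largest eigenvalues of the submatrix $A_{I_aI_a}$. Put $b=2/\sqrt\kappa$. For $j\in I_a$, let $W_j$ be row $j$ of $\sqrt n\,\hat V_a$, projected onto the ball of radius $b$. Define the unobserved matrices
\[
M_a=\frac1n\sum_{j\in I_a}W_jX_j^\top .
\]

\begin{lemma}\label{lem:pilot}
Let $X^\top X\succeq\kappa nI$, $D\ge\log n$ and $n\ge n_0(d,\kappa)$. There are statistics $\hat T_1,\hat T_2,\hat T_3$ and an event in $\cS$ of probability at least $1-2/n$ on which the following holds. The singular values of each $M_a$ lie in $[1/(2b),2]$. Moreover, for an $\cS$-measurable orthogonal matrix $Q$, the matrices $T_a=(M_aQ)^{-1}$ and the error $\epsilon=\max_a\|\hat T_a-T_a\|$ satisfy
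\[
\Ex\bigl[\min(\epsilon^2,1)\mid\cS\bigr]\le C/(nD).
\]
\end{lemma}

\begin{proof}
Let $X_{(a)}$ consist of the rows of $X$ in $I_a$. Consider the event that, for all $a$,
\[
X_{(a)}^\top X_{(a)}\succeq\kappa nI/4\qquad\text{and}\qquad\|(A-P)_{I_aI_a}\|\le C\sqrt D.
\]
It has probability at least $1-2/n$, by Hoeffding's inequality for sampling without replacement and \eqref{eq:LR}. On this event, $V_a=X_{(a)}(X_{(a)}^\top X_{(a)})^{-1/2}$ spans the range of $P_{I_aI_a}$, whose $d$th eigenvalue is at least $\kappa D/4$. The Davis--Kahan theorem gives an orthogonal $O_a$ with $\|\hat V_a-V_aO_a\|_F\le C/\sqrt D$. The rows of $\sqrt nV_aO_a$ lie in the ball of radius $b$, so projection does not increase this error. Thus
\[
M_a=O_a^\top\bigl(X_{(a)}^\top X_{(a)}/n\bigr)^{1/2}+O(D^{-1/2}),
\]
which gives the bounds on the singular values.

For $a\ne a'$ put $G_{aa'}=(nD)^{-1}\sum_{j\in I_a,\,l\in I_{a'}}A_{jl}W_jW_l^\top$. Given $\cS$, this matrix has mean $M_aM_{a'}^\top$, and its entries have variance at most $b^4/(nD)$. Let $\hat M_1$ be the positive square root of the symmetric part of $G_{12}G_{32}^{-1}G_{31}$, and let $\hat M_a=G_{a1}\hat M_1^{-1}$ for $a=2,3$. Set $\hat T_a=\hat M_a^{-1}$, or $\hat T_a=0$ if these operations are undefined.

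Suppose that every $G_{aa'}$ equals its mean. Then $\hat M_1=(M_1M_1^\top)^{1/2}=M_1Q$ for an orthogonal $Q$, and $\hat M_a=M_aM_1^\top\hat M_1^{-1}=M_aQ$ for $a=2,3$. So $\hat T_a=T_a$ in this case. By the bounds on the singular values, the map $(G_{aa'})\mapsto(\hat T_a)$ is $C$-Lipschitz on a ball of radius $c$ about the mean. Hence $\min(\epsilon,1)\le C\max\|G_{aa'}-M_aM_{a'}^\top\|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}\textup{(a)}]
Since $L\le D\le n$, we may assume that $L$ and $n$ exceed any given constant. We work conditionally on $\cS$, on the event of Lemma~\ref{lem:pilot}. Let $s=\sigma/(8b)$.

For $i\in I_a$ write $a(i)=a+1$ modulo $3$. Apply Proposition~\ref{prop:row}, with $s$ in place of $\sigma$, to the variables $(A_{ij})_{j\in I_{a(i)}}$ and the vectors $u_j=W_j/D$. Call the output $Y_i$. Different vertices use disjoint sets of edges, none of which lies within a group. So the $Y_i$ are independent given $\cS$, and their joint law is within total variation $C/L$ of
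\begin{equation}\label{eq:prod}
\bigotimes_iN\bigl(M_{a(i)}X_i,\ s^2I-\Gamma_i\bigr),\qquad\Gamma_i=\sum_{j\in I_{a(i)}}P_{ij}^2u_ju_j^\top .
\end{equation}
If $T_a$ and $\Gamma_i$ were known, we could draw independently
\[
X_i^\circ\sim N\bigl(T_{a(i)}Y_i,\ \sigma^2I-T_{a(i)}(s^2I-\Gamma_i)T_{a(i)}^\top\bigr).
\]
Under \eqref{eq:prod} the $X_i^\circ$ are independent $N(Q^\top X_i,\sigma^2I)$. Hence the law of $X^\circ$ is within $C/L$ of that of $XQ+\sigma\Xi$.

We define $\tilde X_i$ by the same formula, with $\hat T_a$ in place of $T_a$ and $\hat\Gamma_i$ in place of $\Gamma_i$. If the resulting covariance is not positive definite, we set $\tilde X_i=0$. Here $\hat\Gamma_i$ is $\Gamma_i$ with $P$ replaced by $\hat P$, a best rank-$d$ approximation of $A$ with entries clipped to $[0,\rho]$. On the event \eqref{eq:LR} we have $\|\hat P-P\|_F^2\le8d\|A-P\|^2\le CD$. By Cauchy--Schwarz,
\[
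\sum_i\|\hat\Gamma_i-\Gamma_i\|^2\le\frac{C\rho^2n}{D^4}\|\hat P-P\|_F^2\le\frac{C}{nD}.
\]

The estimates $\hat T_a$ and $\hat\Gamma_i$ reuse edges, so we compare $\tilde X$ and $X^\circ$ conditionally on $\cS$, $A$ and $Y$. Both then have independent normal rows. Suppose that \eqref{eq:LR} holds, that $\epsilon\le1$, and that $\sum_i|Y_i|^2\le Cn$. By Lemma~\ref{lem:pilot} and \eqref{eq:prod}, these conditions fail with total probability at most $C/L$. When they hold, $\|T_a\|,\|\hat T_a\|\le4b$, so all the conditional covariance matrices lie between $3\sigma^2I/4$ and $\sigma^2I$. For two normal laws with covariances in this range,
\[
\He^2\bigl(N(m,\Sigma),N(m',\Sigma')\bigr)\le C\bigl(\sigma^{-2}|m-m'|^2+\sigma^{-4}\|\Sigma-\Sigma'\|^2\bigr).
\]
Summing over the rows and using $\sigma\le1$, the conditional squared Hellinger distance between $\tilde X$ and $X^\circ$ is at most
\[
C\Bigl(\frac{n\epsilon^2}{\sigma^2}+\frac{1}{nD\sigma^4}\Bigr).
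\]
Its expectation on our event is at most $C/L+C/L^2$. Thus $\TV(\tilde X,X^\circ)\le C/\sqrt L$, which proves the first assertion. Multiplying $\tilde X$ by an independent Haar matrix gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}\textup{(b)}]
The graph $A$ can be generated by drawing an Erd\H os--R\'enyi graph with edge probability $\rho$, and then keeping each of its edges $ij$ with probability $X_i\cdot X_j$. The first step needs no data. With probability at least $1-ne^{-6D}\ge1-1/n$, it produces an edge set $E$ with maximum degree at most $8D$. Fix such an $E$.

For $a\in\{0,1\}^E$ and $Z\in\mathbb C^{n\times d}$, put $p(a\mid Z)=\prod_{e\in E}p_e(Z)$. Here, for $e=ij$, we let $p_e(Z)=Z_i\cdot Z_j$ if $a_e=1$ and $p_e(Z)=1-Z_i\cdot Z_j$ if $a_e=0$. We have to sample from $p(\cdot\mid X)$. Given data $Y$, define
\[
k(a\mid Y)=\Ex_{\Xi'}\,p(a\mid Y+\ii\sigma\Xi'),
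\]
where $\Xi'$ is an independent copy of $\Xi$. These numbers are real and sum to one. If they are all nonnegative, we sample from $k(\cdot\mid Y)$; otherwise we return the empty graph. Since $k$ is invariant under rotations of $Y$, we may take $Y=X+\sigma\Xi$. Write $\xi_i,\xi_i'$ for the rows of $\Xi,\Xi'$.

We claim that $k(\cdot\mid Y)>0$ on the event $\Omega=\{\sigma|\xi_i|\le\kappa/6\text{ for all }i\}$. On $\Omega$ we have $|Y_i|\le2$ and $p_e(Y)\ge\kappa/2$. So for $e=ij$,
\[
\frac{p_e(Y+\ii\sigma\Xi')}{p_e(Y)}=1+c_e\bigl(\ii\sigma Y_j\cdot\xi_i'+\ii\sigma Y_i\cdot\xi_j'-\sigma^2\xi_i'\cdot\xi_j'\bigr),\qquad|c_e|\le2/\kappa .
\]
Expand the product over $e$ and apply Wick's formula. A pairing links two edges at a common vertex. It therefore decomposes the edges that do not contribute the term $1$ into edge-disjoint trails, and its value is a product over these trails. There are two kinds of trail.
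\begin{itemize}
\item A trail with $m\ge2$ edges may carry linear terms on its two end edges and quadratic terms on the others. Its value has modulus at most $4(2/\kappa)^m\sigma^{2(m-1)}$.
\item A closed trail with $m\ge3$ edges may carry only quadratic terms. Its value has modulus at most $d(2/\kappa)^m\sigma^{2m}$.
\end{itemize}
Let $w(J)$ be the sum of the values of the trails with edge set $J$. Then $k(a\mid Y)=p(a\mid Y)\cZ(E)$. At most $2m(8D)^{m-1}$ trails of either kind with $m$ edges contain a given edge. Hence
\[
\sum_{J\ni e}2^{|J|}|w(J)|\le\sum_{m\ge2}2m(4+d)(4/\kappa)^m(8L)^{m-1}\le1
\]
if $L\le c$. Lemma~\ref{lem:polymer} proves the claim.

The law of our output is thus $\Ex[k(\cdot\mid Y)1_\Omega]$ plus a positive measure of mass $\Pr(\Omega^c)$. Write $1_\Omega=\prod_i(1-\chi_i)$, where $\chi_i=1\{\sigma|\xi_i|>\kappa/6\}$, and expand over subsets $S$ of the vertices. Every nonconstant monomial in the entries of $\xi_i+\ii\xi_i'$ has mean zero. We can therefore integrate out the rows outside $S$ exactly:
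\[
\Ex\Bigl[k(a\mid Y)\prod_{i\in S}\chi_i\Bigr]=\Ex\Bigl[p(a\mid Z^S)\prod_{i\in S}\chi_i\Bigr],
\]
where $Z^S_i=X_i+\sigma(\xi_i+\ii\xi_i')$ for $i\in S$ and $Z_i^S=X_i$ otherwise. The term $S=\emptyset$ is $p(a\mid X)$. With $t_i=|Z_i^S-X_i|$,
\begin{align*}
\sum_a|p(a\mid Z^S)|&=\prod_{ij\in E}\bigl(|Z^S_i\cdot Z^S_j|+|1-Z^S_i\cdot Z^S_j|\bigr)\\
&\le\prod_{ij\in E}(1+2t_i)(1+2t_j)\le\prod_{i\in S}e^{16Dt_i}.
\end{align*}
So the terms with $S\ne\emptyset$ have total $\ell^1$ norm at most $(1+\eta)^n-1$, where
\[
\eta=\Ex\bigl[e^{16D\sigma(|\xi|+|\xi'|)}1\{\sigma|\xi|>\kappa/6\}\bigr]\le C\exp\Bigl(1024D^2\sigma^2-\frac{\kappa^2}{288\sigma^2}\Bigr).
\]
Here we used $16D\sigma|\xi|\le|\xi|^2/8+512D^2\sigma^2$. The exponent equals $(1024L^2-\kappa^2/288)D/L$, which is at most $-3\log n$ if $L\le c$. Since also $\Pr(\Omega^c)\le n\eta$, the total error is at most $C/n$.
\end{proof}

\subsection{Corollaries}

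From now on, $\cX\subset\R^d$ is a compact set with $x\cdot x'\in[0,1]$ for all $x,x'\in\cX$. In particular, $\cX$ lies in the unit ball. Theorem~\ref{thm:gauss} holds for fixed $X$, so it can be integrated over random positions.

\begin{corollary}\label{cor:iid}
Let the $X_i$ be i.i.d.\ from a law $F$ on $\cX$ with $\Ex[X_1X_1^\top]\succeq2\kappa I$. Let $D\ge\log n$ and $\sigma\le1$. Then
\[
\TV\bigl((X,\tilde XU),\ (X,(X+\sigma\Xi)U)\bigr)\le C/(\sigma\sqrt D).
\]
Thus, up to this error and a common rotation, the rows of $\tilde X$ are an i.i.d.\ sample from $F*N(0,\sigma^2I)$.
\end{corollary}

\begin{proof}
By Chebyshev's inequality, $X^\top X\succeq\kappa nI$ with probability at least $1-C/n$. Apply Theorem~\ref{thm:gauss}(a) conditionally on $X$.
\end{proof}

For example, take a stochastic blockmodel with weights $\pi_a>0$ and a positive semidefinite block matrix $\rho(x_a\cdot x_{a'})$ of rank $d$. If $\sigma^2D\to\infty$, the whole embedding, jointly with the true labels, is asymptotically indistinguishable from a rotated sample of the normal mixture $\sum_a\pi_aN(x_a,\sigma^2I)$.

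\section{Asymptotic equivalence with the latent positions}\label{sec:equiv}

We now let the $X_i$ be i.i.d.\ with an unknown density $f$, and regard $f$ as the parameter of $\cG_n(\rho)$ and $\cN_n(\sigma)$. Let $\cL_n$ be the experiment of observing $XU$. This is equivalent to observing the Gram matrix $XX^\top$, or the matrix $P$ of edge probabilities. In particular $\delta(\cL_n,\cG_n(\rho))=0$, and the Le Cam distance between the two experiments is $\delta(\cG_n(\rho),\cL_n)$.

\begin{definition}[Smoothness class]\label{def:class}
Let $\beta>1$, and let $\lfloor\beta\rfloor$ be the largest integer strictly less than $\beta$. The class $\cF(\beta,R)$ consists of the probability densities $f=g^2$ on $\R^d$ such that $g\ge0$ vanishes outside $\cX$, is $\lfloor\beta\rfloor$ times differentiable, and satisfies
\begin{align*}
|\partial^\alpha g(x)-\partial^\alpha g(y)|&\le R|x-y|^{\beta-\lfloor\beta\rfloor}&&(|\alpha|=\lfloor\beta\rfloor),\\
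|\partial^\alpha g(x)|&\le R\,g(x)^{1-|\alpha|/\beta}&&(1\le|\alpha|\le\lfloor\beta\rfloor).
\end{align*}
\end{definition}

The second condition is the flatness condition of \citet{ray}. It is a restriction only where $f$ is small, and for $\beta\le2$ it follows from the first with a different constant. For instance, when $\cX=[0,1]$, a Beta density with both parameters at least $2\beta+1$ belongs to $\cF(\beta,R)$ for large $R$. Flatness implies that $g^{1/\beta}$ is Lipschitz. Hence $f\le C$, and $\Ex[X_1X_1^\top]\succeq cI$ uniformly over the class. In this section constants may depend on $d$, $\beta$, $R$ and $\cX$.

\begin{theorem}\label{thm:equiv}
Let the parameter set be $\cF(\beta,R)$ with $\beta>1$, and let $\gamma$ be as in \eqref{eq:gamma}.

\textup{(a)} We have $\delta(\cG_n(\rho),\cL_n)\le C\,(n^\gamma/(n\rho))^{1/4}$. In particular, the graph and its latent positions are asymptotically equivalent if $n\rho/n^\gamma\to\infty$.

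\textup{(b)} Suppose that $\cX$ has nonempty interior and $R\ge R_0(\beta,\cX)$. If $n\rho/n^\gamma\to0$, then $\delta(\cG_n(\rho),\cL_n)\to1$.
\end{theorem}

Note that $\gamma=1/\beta$ for $\beta\le2$ and $\gamma=(d+4)/(4\beta+2d)$ for $\beta\ge2$. Theorem~\ref{thm:gauss} reduces both parts to statements about Gaussian measurement error. Write $f_t=f*\varphi_t$ and $f_0=f$.

\begin{proposition}\label{prop:denoise}
Let $\sigma\le1$. There is a Markov kernel which, for every $f$ as in Definition~\ref{def:class} with $\cX$ replaced by the unit ball, maps $n$ independent observations from $f_{\sigma^2}$ to within total variation $C(\sigma^2n^\gamma)^{\min(1,\beta/2)}$ of $n$ independent observations from $f$.
\end{proposition}

For $\beta\le2$ the identity kernel will do. For $\beta>2$ we run the heat flow backwards with an estimated score. The first lemma measures the error of this step. Here $\Delta$ is the Laplacian.

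\begin{lemma}\label{lem:flow}
Let $v_t(x)$ be a smooth, compactly supported vector field on $[0,\sigma^2]\times\R^d$. Let $\Psi_t$ be the flow of $-v_t/2$ with $\Psi_0$ the identity. If $Y\sim f_{\sigma^2}$, then the density $\mu$ of $\Psi_{\sigma^2}^{-1}(Y)$ satisfies
\[
\He(\mu,f)\le\frac14\int_0^{\sigma^2}\Bigl(\int\frac{(\Delta f_t-\dv(f_tv_t))^2}{f_t}\,dx\Bigr)^{1/2}dt .
\]
\end{lemma}

\begin{proof}
Put $\mu_t=(f_t\circ\Psi_t)\det\nabla\Psi_t$. Then $\mu_{\sigma^2}=\mu$, and $\mu_t\to f$ pointwise as $t\to0$. The heat equation and Liouville's formula give
\[
\partial_t\mu_t=\tfrac12\bigl[(\Delta f_t-\dv(f_tv_t))\circ\Psi_t\bigr]\det\nabla\Psi_t.
\]
Compute $\|\partial_t\sqrt{\mu_t}\|_{L^2}$ by changing variables, and integrate over $t$.
\end{proof}

For the next two lemmas, let $\beta>2$ and put
\[
h=n^{-1/(2\beta+d)},\qquad\ell(x)=g(x)^{1/\beta}+h .
\]
Assume that $\sigma^2\le h^2/2$. The function $\ell$ is Lipschitz, and flatness gives $|\nabla^kf|\le Cg^{2-k/\beta}$ for $k\le2$. Consequently
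\begin{equation}\label{eq:ft}
|\nabla^kf_t|\le C\ell^{2\beta-k}\qquad(k\le2,\ t\le h^2).
\end{equation}
Suppose that we have $m\ge n/3$ independent observations $Y_l$ from $f_s$, where $s\in\{0,\sigma^2\}$ is known. Let $J=\lfloor\beta\rfloor+1$. Choose $c_1,\dots,c_J$ so that $\sum_jc_jq(j)=q(0)$ for all polynomials $q$ of degree less than $J$. Define
\[
\hat f_t(x)=\frac1m\sum_{l=1}^m\sum_{j=1}^Jc_j\,\varphi_{t+jh^2-s}(x-Y_l),\qquad0\le t\le\sigma^2 .
\]

\begin{lemma}\label{lem:est}
For every $p\ge2$, the variable
\[
\eta=\eta_t(x)=1+\sum_{k=0}^2\frac{|\nabla^k(\hat f_t-f_t)(x)|}{\ell(x)^\beta h^{\beta-k}}
\]
satisfies $\Ex\eta^p\le C_p$, uniformly in $x$ and $t$.
\end{lemma}

\begin{proof}
Fix $x$, write $\ell=\ell(x)$, and let $q(z)$ be the Taylor polynomial of $g(x+z)$ of degree $\lfloor\beta\rfloor$. For $k\le2$,
\[
|\nabla^k(g(x+z)-q(z))|\le C|z|^{\beta-k},\qquad|\nabla^k(g(x+z)+q(z))|\le C(\ell+|z|)^{\beta-k}.
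\]
By Leibniz's rule, $|\nabla^k(f(x+z)-q(z)^2)|\le C(\ell+|z|)^\beta|z|^{\beta-k}$. Now
\[
\Ex\hat f_t-f_t=\Bigl(\sum_jc_j\varphi_{t+jh^2}-\varphi_t\Bigr)*f,
\]
and the kernel in parentheses annihilates polynomials of degree at most $2\lfloor\beta\rfloor$. So the bias of $\nabla^k\hat f_t(x)$ is at most $C\ell^\beta h^{\beta-k}$.

Each variance $t+jh^2-s$ is of order $h^2$. By \eqref{eq:ft}, the contribution of one observation to $m\nabla^k\hat f_t(x)$ has $p$th absolute moment at most $C_ph^{d-p(d+k)}\ell^{2\beta}$. Since $nh^d=h^{-2\beta}$, Rosenthal's inequality bounds the $p$th central moment of $\nabla^k\hat f_t(x)$ by
\[
C_p\bigl[(\ell^{2\beta}h^{2\beta-2k})^{p/2}+h^{2\beta(p-1)-pk}\ell^{2\beta}\bigr]\le C_p(\ell^\beta h^{\beta-k})^p .\qedhere
\]
\end{proof}

Fix a smooth function $\psi_0$ that vanishes on $(-\infty,1/2]$ and equals $1/u$ for $u\ge1$. Put $\psi(u)=h^{-2\beta}\psi_0(h^{-2\beta}u)$, so that
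\begin{equation}\label{eq:psi}
|\psi^{(r)}(u)|\le C\max(u,h^{2\beta})^{-1-r}\qquad(r\le2).
\end{equation}
Our estimated score is $v_t=\psi(\hat f_t)\nabla\hat f_t$. It is smooth and compactly supported.

\begin{lemma}\label{lem:score}
For $0<t\le\sigma^2$,
\[
\Ex\int\frac{(\Delta f_t-\dv(f_tv_t))^2}{f_t}\,dx\le Ch^{2\beta-4}.
\]
\end{lemma}

\begin{proof}
First consider the region $\{\ell>C_0h\}$, which lies in the unit ball. Since $g^{1/\beta}$ is Lipschitz and $t\le h^2$, for $C_0$ large we have $f_t\ge\frac12(\ell/2)^{2\beta}>h^{2\beta}$ there. Thus $s_t=\nabla\log f_t$ equals $\psi(f_t)\nabla f_t$ on this region. As $\Delta f_t=\dv(f_ts_t)$, \eqref{eq:ft} bounds the integrand by
\begin{equation}\label{eq:high}
C\ell^{2\beta-2}|v_t-s_t|^2+C\ell^{2\beta}|\nabla(v_t-s_t)|^2 .
\end{equation}
Put $e=\hat f_t-f_t$ and $F_\lambda=f_t+\lambda e$ for $\lambda\in[0,1]$. Then
\[
v_t-s_t=\int_0^1\nabla\bigl[\psi(F_\lambda)e\bigr]\,d\lambda .
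\]
At each point, either $|e|\le f_t/2$ or $\eta\ell^\beta h^\beta\ge c\ell^{2\beta}$. In both cases $\max(F_\lambda,h^{2\beta})\ge c\ell^{2\beta}/\eta^2$. Also $|\nabla^kF_\lambda|\le C\eta\ell^{2\beta-k}$ for $k\le2$. By \eqref{eq:psi} and the chain rule, $|\nabla^k[\psi(F_\lambda)]|\le C\eta^8\ell^{-2\beta-k}$. Therefore
\[
|\nabla^k[\psi(F_\lambda)e]|\le C\eta^9\ell^{-\beta}h^{\beta-k}\qquad(k\le2).
\]
So \eqref{eq:high} is at most $C\eta^{18}h^{2\beta-4}$, and Lemma~\ref{lem:est} gives the required bound on this region.

On $\{\ell\le C_0h\}$ we have $|\nabla^k\hat f_t|\le C\eta h^{2\beta-k}$. Hence $|v_t|\le C\eta/h$ and $|\nabla v_t|\le C\eta^2/h^2$. The expected integrand is then at most
\[
C\sum_{k=0}^2h^{2k-4}\,|\nabla^kf_t|^2/f_t.
\]
By Cauchy--Schwarz, $|\nabla^kf_t|^2/f_t\le C\varphi_t*g^{2-2k/\beta}$. At a point $x$ of the present region, this is at most
\[
C\,\Ex\bigl[(h+h|\xi|)^{2\beta-2k}\,1\{|x+\sqrt t\,\xi|\le1\}\bigr].
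\]
The integral of the last expression over all $x$ is at most $Ch^{2\beta-2k}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:denoise}]
Let $\beta\le2$. Then $g(x+z)=g(x)+\nabla g(x)\cdot z+O(|z|^\beta)$. The triangle inequality in $L^2(\xi)$ gives
\[
\bigl|\sqrt{f_{\sigma^2}}-(g^2+\sigma^2|\nabla g|^2)^{1/2}\bigr|\le C\sigma^\beta.
\]
Moreover, by flatness,
\[
0\le(g^2+\sigma^2|\nabla g|^2)^{1/2}-g\le C\min\bigl(\sigma g^{1-1/\beta},\ \sigma^2g^{1-2/\beta}\bigr)\le C\sigma^\beta,
\]
where we use the first bound if $g\le\sigma^\beta$ and the second otherwise. The mass of $f_{\sigma^2}$ outside the ball of radius $2$ is at most $C\sigma^4$. So $\He(f_{\sigma^2},f)\le C\sigma^\beta$, and the identity kernel has error at most $C\sqrt n\,\sigma^\beta=C(\sigma^2n^\gamma)^{\beta/2}$.

Let $\beta>2$. We may assume that $\sigma^2n^\gamma\le1/2$. Since $n^\gamma=h^{-(d+4)/2}$, this implies $\sigma^2\le h^2/2$. Split the sample into two halves. Build $v_t$ from the first half, with $s=\sigma^2$, and apply $\Psi_{\sigma^2}^{-1}$ to each point of the second half. Given the first half, the new points are i.i.d.\ with a density $\mu$. Lemmas~\ref{lem:flow} and~\ref{lem:score} give $\Ex\He(\mu,f)\le C\sigma^2h^{\beta-2}$. The two halves are therefore jointly within total variation
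\[
C\sqrt n\,\sigma^2h^{\beta-2}=C\sigma^2n^\gamma
\]
of independent samples from $f_{\sigma^2}$ and from $f$. Now build $v_t$ from the new second half, with $s=0$, and use it to transport the first half. The same bound applies to this step, and the two errors add.
\end{proof}

The next proposition shows that this noise level cannot be exceeded.

\begin{proposition}\label{prop:lower}
Suppose that $\cX$ has nonempty interior and $R\ge R_0(\beta,\cX)$. There are $\kappa>0$ and a set $\cX_0\subset\cX$, on which all inner products lie in $[\kappa,1-\kappa]$, with the following property. If $\sigma^2n^\gamma\to\infty$, then $\delta(\cN_n(\sigma),\cL_n)\to1$ on the members of $\cF(\beta,R)$ supported in $\cX_0$.
\end{proposition}

\begin{proof}
We construct a Bayes problem, with loss in $\{0,1\}$, whose risk tends to $0$ in $\cL_n$. We show that its risk tends to $1$ even if the unrotated matrix $Y=X+\sigma\Xi$ is observed.

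\emph{Step 1: the prior.}
Choose closed balls $\mathsf B_0,\dots,\mathsf B_d$ in the interior of $\cX$, with centers $z_0,\dots,z_d$. We require that $z_1,\dots,z_d$ be linearly independent and that the ranges of $|x|$ on the balls be disjoint. Let $\cX_0$ be their union. Inner products of interior points lie in $(0,1)$, so $\kappa$ exists by compactness.

Let $f_*=g_0^{2\lceil\beta\rceil}$ be a density, where $g_0$ is a sum of nonzero, nonnegative, smooth radial bumps, one on each ball. We take $g_0$ to be constant and positive on a neighborhood of a cube centered at $z_0$. Put
\[
k=\begin{cases}\max(n^{1/(2\beta+d)},1/\sigma),&\beta\le2,\\ n^{1/(2\beta+d)},&\beta>2,\end{cases}\qquad\tau=\min(1,k^2\sigma^2).
\]
Let $N$ be a $d$th power of an integer with $N\asymp nk^{-2\beta}$. If $\beta\le2$, then $\tau=1$ and $N\asymp\min(n^{d/(2\beta+d)},n\sigma^{2\beta})$. If $\beta>2$, then $\tau\sqrt N\asymp\min(k^{d/2},\sigma^2n^\gamma)$. In both cases
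\begin{equation}\label{eq:scales}
\tau\sqrt N\to\infty,\qquad N\le Ck^d,\qquad Nk^2/n\to0 .
\end{equation}

Divide the cube into $N$ congruent cells with centers $x_j$ and side $w\asymp N^{-1/d}\ge c/k$. Fix a smooth function $\chi$ with values in $[0,1]$, even in each coordinate, supported in $(-\frac14,\frac14)^d$ and equal to $1$ on $[-\frac18,\frac18]^d$. Define
\[
\psi_j(x)=k^{-\beta}\chi\Bigl(\frac{x-x_j}{w}\Bigr)\sin\bigl(k(x-x_j)_1\bigr),\qquad f^\theta=f_*\Bigl(1+\sum_{j=1}^N\theta_j\psi_j\Bigr),
\]
with $\theta$ uniform on $\{-1,1\}^N$. Each $\psi_j$ is odd under reflection of the first coordinate about $x_j$. Also
\[
|\partial^\alpha\psi_j|\le C_\alpha k^{|\alpha|-\beta},\qquad\int(\partial_1\psi_j)^2\asymp k^2/n.
\]
It follows that $f^\theta\in\cF(\beta,R)$ for $R\ge R_0$ and $n$ large.

Given $X$, the $\theta_j$ are independent with means
\[
m_j=\tanh\Lambda_j,\qquad\Lambda_j=\sum_i\lambda_j(X_i),\qquad\lambda_j=\operatorname{artanh}\psi_j .
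\]
By reflection symmetry, $\mu_n=\Ex[|m-\theta|^2\mid\theta]$ does not depend on $\theta$. Changing one $X_i$ changes $|m-\theta|^2$ by at most $Ck^{-\beta}$. The Efron--Stein inequality therefore gives
\begin{equation}\label{eq:conc}
|m-\theta|^2=\mu_n+O_\Pr(\sqrt N).
\end{equation}
By \eqref{eq:scales} we can choose $r=r_n$ with $\sqrt N\ll r^2\ll N\tau$. The loss of an action $\hat\theta\in[-1,1]^N$ is the indicator of $|\hat\theta-\theta|^2>\mu_n+r^2/4$.

\emph{Step 2: the risk in $\cL_n$ tends to zero.}
The norm $|X_i|$ reveals which ball contains $X_i$. Let $\bar X_a$ be the mean of the points in $\mathsf B_a$, and let $M$ be the matrix with $M\bar X_a=z_a$ for $a=1,\dots,d$. Then $\epsilon=\|M-I\|=O_\Pr(n^{-1/2})$. The vectors $MX_i$ are unchanged when the sample is rotated, so they are observable in $\cL_n$. Put
\[
\tilde m_j=\tanh\sum_{i:X_i\in\mathsf B_0}\lambda_j(MX_i).
\]
Condition on $\theta$, on the ball of each point, and on the points outside $\mathsf B_0$. The remaining points are i.i.d., with density proportional to $f^\theta$ on $\mathsf B_0$. By \eqref{eq:scales}, $\epsilon=o_\Pr(w)$. So with probability tending to one, the function $\omega_j(x)=\lambda_j(Mx)-\lambda_j(x)$ is supported in cell $j$ and bounded by $Ck^{1-\beta}\epsilon$. Its Lebesgue integral is zero, because that of $\lambda_j$ is. Hence $\sum_i\omega_j(X_i)$ has conditional mean and variance bounded by
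\[
Cn\int|\omega_j\psi_j|\le Ck\epsilon\qquad\text{and}\qquad Cn\int\omega_j^2\le Ck^2\epsilon^2 ,
\]
respectively. Thus $|\tilde m-m|^2=O_\Pr(Nk^2/n)=o_\Pr(1)$. By \eqref{eq:conc}, $|\tilde m-\theta|^2=\mu_n+O_\Pr(\sqrt N)$, so the risk of $\tilde m$ tends to zero.

\emph{Step 3: $m$ cannot be recovered from $Y$.}
Let $\hat\theta$ be any randomized estimator based on $Y$, and put $u=m-\hat\theta$. We show that $\Pr(|u|\le r)\to0$, uniformly over estimators. Condition on $\theta$ and on the randomization. Let $b_j=k^{-2}\partial_1\psi_j$, and let $\mathcal D_j=\sum_ib_j(X_i)\,\partial/\partial X_{i1}$, acting with $Y$ fixed. Integration by parts against the joint density of $(X,Y)$ gives $\Ex[\mathcal D_jF]=-\Ex[FS_j]$ for bounded $F$ with bounded derivatives in $X$, where
\[
S_j=\sum_i\Bigl[\partial_1b_j(X_i)+b_j(X_i)\Bigl(\partial_1\log f^\theta(X_i)+\frac{(Y_i-X_i)_1}{\sigma^2}\Bigr)\Bigr].
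\]
The summands are i.i.d.\ and centered, and they vanish unless $X_i$ is in cell $j$. Hence
\[
\Ex S_j^2\le C(n/N)k^{-2\beta}\bigl(1+(k\sigma)^{-2}\bigr)\le C/\tau .
\]
We have $\mathcal D_jm_l=0$ for $l\ne j$, and
\[
B_j:=\mathcal D_jm_j=\frac{T_j}{\cosh^2\Lambda_j},\qquad T_j=\frac1{k^2}\sum_i\frac{(\partial_1\psi_j)^2}{1-\psi_j^2}(X_i)\ge0 .
\]
Here $\Ex T_j\asymp1$, $\operatorname{Var}T_j\le Ck^{-2\beta}$ and $\Ex\Lambda_j^2\le C$. Fix $\varepsilon>0$. By Markov's inequality, with probability at least $1-\varepsilon$ at least half of the $\Lambda_j^2$ are at most $C/\varepsilon$. Also, all but $o_\Pr(N)$ of the $T_j$ are at least $c$. So for large $n$,
\begin{equation}\label{eq:B}
\Pr\Bigl(\sum_jB_j\ge c_\varepsilon N\Bigr)\ge1-2\varepsilon .
\end{equation}
Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Apply integration by parts to $F=\vartheta(|u|^2/r^2)u_j$ and sum over $j$. With $\vartheta$ and $\vartheta'$ evaluated at $|u|^2/r^2$, we obtain
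\[
\Ex\Bigl[\vartheta\sum_jB_j\Bigr]=-\Ex\Bigl[\vartheta\sum_ju_jS_j\Bigr]-\frac{2}{r^2}\Ex\Bigl[\vartheta'\sum_ju_j^2B_j\Bigr].
\]
The first term on the right is at most $Cr\sqrt{N/\tau}=o(N)$. The second is at most $C\,\Ex\max_jT_j\le C\sqrt N$. By \eqref{eq:B}, $\Pr(|u|\le r)\le2\varepsilon+o(1)$, and $\varepsilon$ was arbitrary.

\emph{Step 4: the risk based on $Y$ tends to one.}
We have
\[
|\hat\theta-\theta|^2=|m-\theta|^2+|u|^2-2u\cdot(m-\theta).
\]
Given $X$ and $\hat\theta$, the last term is centered with variance at most $4|u|^2$. By Step 3 and \eqref{eq:conc}, $|\hat\theta-\theta|^2>\mu_n+r^2/4$ with probability tending to one, uniformly over estimators. The difference between the two Bayes risks is a lower bound for the deficiency, and it tends to one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
(a) We may assume that $n$ is large and $D\ge n^\gamma$, so that $D\ge\log n$. Take $\sigma^2=(Dn^\gamma)^{-1/2}$. Corollary~\ref{cor:iid} gives
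\[
\delta(\cG_n(\rho),\cN_n(\sigma))\le C(n^\gamma/D)^{1/4}.
\]
Given $U$, the rows of $(X+\sigma\Xi)U$ are i.i.d.\ from a rotation of $f$ convolved with $\varphi_{\sigma^2}$. The rotated density satisfies the conditions of Definition~\ref{def:class} on the unit ball, with $CR$ in place of $R$. Applying Proposition~\ref{prop:denoise} conditionally on $U$ gives
\[
\delta(\cN_n(\sigma),\cL_n)\le C(n^\gamma/D)^{\min(1/2,\,\beta/4)}.
\]
Since $\beta>1$, the triangle inequality proves (a).

(b) Deleting edges at random turns $\cG_n(\rho)$ into $\cG_n(\rho')$ for any $\rho'<\rho$. We may therefore increase $D$ to $\max(D,\log n)$. Restricting the parameter set can only decrease the deficiency, so we restrict to the densities in Proposition~\ref{prop:lower}. Take $\sigma^2=c/D$, with $c$ from Theorem~\ref{thm:gauss}(b). That theorem, applied conditionally on $X$, gives
\[
\delta(\cG_n(\rho),\cL_n)\ge\delta(\cN_n(\sigma),\cL_n)-C/n .
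\]
Since $\sigma^2n^\gamma\to\infty$, the right side tends to one.
\end{proof}

Composing the kernel of part (a) with any statistic gives the following.

\begin{corollary}
Let $n\rho/n^\gamma\to\infty$, and let $T_n(X)$ be any statistic, with values in any measurable space, that is invariant under rotations of the latent sample. There is a randomized statistic $\tilde T_n(A)$ such that
\[
\sup_{f\in\cF(\beta,R)}\TV\bigl(\tilde T_n(A),T_n(X)\bigr)\to0 .
\]
\end{corollary}

This also addresses the question of Fisher information, for parameters of the latent distribution. Every parametric subfamily of $\cF(\beta,R)$ has the same limit experiments in $\cG_n(\rho)$ as in $\cL_n$. For example, if $d=1$ and $\cX=[0,1]$, then $\cL_n$ is equivalent to an ordinary i.i.d.\ sample. For a regular family $f_\theta$ in $\cF(\beta,R)$, the asymptotic information in the graph is then the classical $n\int(\partial_\theta f_\theta)^2/f_\theta$.

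\section{Discussion}\label{sec:disc}

For fixed latent positions satisfying both conditions of Theorem~\ref{thm:gauss}, a random dot product graph lies, up to error $\varepsilon$, between Gaussian location experiments with variances $c/(n\rho)$ and $C/(\varepsilon^2n\rho)$. For a latent density in $\cF(\beta,R)$ and degrees above $n^\gamma$, the randomness of the edges costs nothing asymptotically. In that range a sparse graph is as informative about $f$ as the exact matrix of edge probabilities.

Theorem~\ref{thm:gauss}(a) concerns a randomized embedding, not the unmodified adjacency spectral embedding. For its error to vanish, the noise variance must exceed $1/(n\rho)$ by a factor that diverges, however slowly. This is harmless for Theorem~\ref{thm:equiv}, but it means that the Gaussian comparison does not give sharp constants for recovering individual positions or labels. We do not know whether a bounded factor suffices. We have also not determined the Le Cam distance in the critical window $n\rho\asymp n^\gamma$.

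Our kernels use the dimension $d$ and the scale $\rho$, and the denoising step uses $\beta$. Adaptive versions would be useful in practice. Finally, the simulation of the graph in Theorem~\ref{thm:gauss}(b) relies mainly on the link being a low-degree polynomial. It is natural to ask for analogues of both theorems for indefinite inner products and for smooth links of infinite rank.

\end{document}
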